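\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\Pp}{\mathsf P}
\newcommand{\E}{\mathsf E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Gs}{\mathsf G}
\newcommand{\Ds}{\mathsf D}
\newcommand{\neglig}{O(\e^\infty)}
\DeclareMathOperator{\sgn}{sgn}
\subjclass{60J60, 37C29, 34C07, 35B27}
\keywords{Vanishing noise limit, invariant distributions, heteroclinic networks, period annuli, effective diffusivity}

\begin{document}
\title{Vanishing noise limits of invariant distributions in two dimensions}
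\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider white noise perturbations of an arbitrary real-analytic flow on the two-sphere with nondegenerate equilibria. We prove that the invariant distribution, conditioned on a neighborhood of any stable Freidlin--Wentzell class, converges as the noise vanishes. For generic noise the invariant distribution itself converges. A class may consist of several heteroclinic networks and period annuli, and neither nonresonance nor strict stability is assumed. A finite combinatorial rule determines which parts of the class carry the limit. We also find the exact asymptotics of the effective diffusivity of compressible cellular flows with mirror symmetry. This confirms the rates conjectured by Bakhtin, Chen and Pajor-Gyulai, and shows that the classical square root law belongs to a family of laws with continuously varying exponents.
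\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The setting and the question}
Let $b$ be a smooth vector field on a closed oriented surface $M$. Let $\Lc$ be a smooth elliptic second order operator with $\Lc1=0$. We study the diffusion with generator $b\cdot\nabla+\e^2\Lc$, which in a chart solves
\[
dX_t=(b+\e^2\beta)(X_t)\,dt+\e\sigma(X_t)\,dB_t .
\]
It has a unique invariant distribution $\mu_\e$. A question going back to Kolmogorov asks whether $\mu_\e$ converges as $\e\to0$, and which invariant measure of the flow is selected.

The Freidlin--Wentzell theory \cite[Chapter 6]{FW} answers a part of it. Let $\Vc(z,z')$ be the quasipotential, the infimum of the action over paths from $z$ to $z'$. Two points are equivalent if $\Vc(z,z')=\Vc(z',z)=0$. An equivalence class $\Kc$ is \emph{stable} if $\Vc(\Kc,z)>0$ for all $z\notin\Kc$. The theory tells which stable classes carry $\mu_\e$, but not how the mass is distributed inside a class. That is known for hyperbolic attractors and some of their generalizations \cite{Kif,CY}, and for Hamiltonian flows \cite[Chapter 8]{FW}. For general flows the available results locate the support of the limit points \cite{HJLY}, or assume a positive invariant density \cite{QSY}.

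Already in dimension two, a stable class can contain heteroclinic networks and annuli of closed orbits. Diffusion near a network was studied heuristically in \cite{SH,ASK}, and rigorously on logarithmic time scales in \cite{Bak,AB}. Bakhtin, Chen and Pajor-Gyulai \cite{BCP} proved, for smoothly linearizable saddles, that the probability of leaving a cell along a given chain of connections decays as a power of $\e$. In their Section 6 they argued informally that for strictly stable networks these powers should determine the limit of $\mu_\e$ and the effective diffusivity.

Our goal is to settle the convergence question for every analytic flow on the sphere with nondegenerate equilibria. This requires treating polycycles that attract only weakly, or not at all. A polycycle of the last kind bounds an annulus of closed orbits. The Hamiltonian theory does not apply to it, because a saddle with nonzero divergence admits no positive continuous invariant density.

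\subsection{The main result: existence of the limit and the selection rule}

\begin{theorem}\label{th:main}
Let $b$ be a real-analytic vector field on $S^2$ such that $\det Db\ne0$ at each zero.
\begin{enumerate}
\item Let $\Lc$ be arbitrary, let $\Kc$ be a stable class, and let $U$ be a neighborhood of $\Kc$ whose closure lies in the basin of $\Kc$. Then $\mu_\e(\,\cdot\mid U)$ converges weakly, as $\e\to0$, to a probability measure $\mu_\Kc$ on $\Kc$ that does not depend on $U$.
\item Every limit point of $\mu_\e$ is a convex combination of the measures $\mu_\Kc$. For an open dense set of operators $\Lc$, in the $C^\infty$ topology, $\mu_\e$ converges to one of them.
\end{enumerate}
\end{theorem}

Genericity is used only to exclude ties between different classes at the exponential scale. We make no claim about such ties, or about degenerate equilibria.

We now describe $\mu_\Kc$. The description is valid for smooth fields on any $M$.

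A \emph{network} $\Gamma$ is a connected set made of finitely many hyperbolic saddles and all their separatrices, each of which runs between saddles of $\Gamma$. The separatrices are called \emph{edges}. Let $\lambda_e>0$ and $-\rho_e\lambda_e<0$ be the eigenvalues at the saddle where the edge $e$ ends. An orbit running along $e$ on the side $s\in\{+,-\}$ (left or right) continues along an edge $e^s$, on the same side. The \emph{lane} of $(e,s)$ is the sequence
\[
e_0=e,\qquad e_{i+1}=e_i^s,\qquad\text{with}\qquad r_i=\rho_{e_0}\cdots\rho_{e_{i-1}},\quad r_0=1 .
\]
Along a lane, a small distance $h$ from $e_0$ becomes a distance of order $h^{r_i}$ from $e_i$.

Lanes are periodic. One period, together with its side, is a \emph{face} $F$, and we write $N$ for its length. If $F$ is not repelling then $r_N\ge1$. Starting the lane at an index in $\{1,\dots,N\}$ where $r_i$ is maximal, we obtain an edge $e_F$ whose lane satisfies
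\begin{equation}\label{eq:tight}
r_i\le r_N,\qquad 0\le i\le N .
\end{equation}
Let $P_F(h)$, $h>0$, be the return map of $F$ on a transversal to $e_F$, and let $D(h)=P_F(h)-h$. With $l=\log\e^{-1}$, we distinguish three kinds of faces and give each a weight $n_F(\e)$:
\[
\begin{array}{lll}
\text{\emph{strong}:}& \limsup_{h\to0}P_F(h)/h<1,& n_F=l;\\[2pt]
\text{\emph{weak}:}& D(h)\sim-c\,h^{1+\gamma}\log^k(1/h),\ \ c,\gamma>0,\ k\ge0,& n_F=\e^{-\frac{\gamma}{2+\gamma}}\,l^{1-\frac{k}{2+\gamma}};\\[2pt]
\text{\emph{neutral}:}& D(h)=0\text{ for small }h,& n_F=\e^{-1}.
\end{array}
\]
A network is \emph{admissible} if each face is of one of these kinds, and distinct faces $F$ border distinct components $\Omega_F$ of $M\setminus\Gamma$. The second condition is automatic on the sphere.

An \emph{admissible attractor} is a compact, connected, asymptotically stable set $\Kc$, possibly all of $M$, that is a finite union of admissible networks, period annuli and centers. We require that each end of an annulus is a neutral face or a center, and that each neutral face is an end of an annulus. We also require that near each center $b$ has a smooth first integral with a nondegenerate minimum. Under the assumptions of Theorem~\ref{th:main}, every stable class turns out to be a point, a limit cycle or an admissible attractor.

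For every $(e,s)$ and every $j\ge1$ such that $r_j\ge r_i$ for all $1\le i<j$, draw an \emph{arrow}
\begin{equation}\label{eq:arrow}
e\to e_j\qquad\text{of cost}\qquad \theta=(1/r_j-1)_+ .
\end{equation}
Let $\omega(e,e')$ be the least cost of a path of arrows from $e$ to $e'$, with $\omega(e,e)=0$. It is finite, because $j=1$ is always allowed and a network is strongly connected. Let $W(e)$ be the minimum of $\sum\omega(e',e'')$ over all spanning trees on the set of edges that are directed towards $e$.

The annuli of $\Kc$ separate $M$, so they join the networks of $\Kc$ into a tree. We add a constant to $W$ on each network so that $W(e_F)=W(e_{F'})$ whenever $F$ and $F'$ are the two ends of an annulus.

\begin{theorem}\label{th:rule}
Let $\Kc$ be an admissible attractor containing a saddle, and let $U$ be as in Theorem~\ref{th:main}. Let $\mathcal F$ be the set of faces for which $\e^{W(e_F)}n_F(\e)$ has the largest order as $\e\to0$. Then $\mu_\e(\,\cdot\mid U)$ converges weakly to the normalization of $\sum_{F\in\mathcal F}\nu_F$, where the $\nu_F$ are finite nonzero measures. If $F$ is strong or weak, $\nu_F$ is carried by the saddles of its network. If $F$ is neutral, $\nu_F$ is a multiple of the smooth measure \eqref{eq:mA} on the adjacent annulus.
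\end{theorem}

The set $\mathcal F$ does not depend on $\Lc$. The mechanism behind the costs \eqref{eq:arrow}, an unusually long stay near a saddle, and the role of record values are due to \cite{BCP}. We do not use the estimates of that paper, since we must allow resonances. A related polynomial hierarchy, for perturbations of degenerate diffusions, is obtained in \cite{KL}.

\subsection{Effective diffusivity of cellular flows}
Let $b$ and $\Lc$ on $\R^2$ be invariant under reflections in the lines of a square grid. Suppose that the boundary of a cell is a cycle $F$ of four hyperbolic saddles, and that one of the following holds:
\begin{itemize}
\item $F$ is strong or weak, and attracts the whole open cell except for one source;
\item $F$ is neutral, and the open cell is a period annulus around a center of the kind described above.
\end{itemize}
For fixed $\e$, the vector $X_t/\sqrt t$ is asymptotically Gaussian as $t\to\infty$ \cite{BLP}. By symmetry its covariance is a diagonal matrix $\mathrm{diag}(\Ds^1_\e,\Ds^2_\e)$. Compute $\omega$ using the four sides of one cell only. Let $\theta_1$ be the larger of the numbers $\omega(e_F,e)$ for the two vertical sides $e$, and define $\theta_2$ likewise for the horizontal sides.

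\begin{theorem}\label{th:diff}
There are $c_1,c_2>0$ such that $\Ds^i_\e\sim c_i\,\e^{\theta_i}/n_F(\e)$ as $\e\to0$.
\end{theorem}

In the example of \cite[Section 6]{BCP} the indices after $e_F$ are $\rho_1,\rho_2,\rho_3<1$, and the product of all four exceeds $1$. We obtain
\[
\Ds^1_\e\sim c_1\e^{1/\rho_1+1/\rho_2-2}/l,\qquad \Ds^2_\e\sim c_2\e^{1/\rho_1+1/\rho_2+1/\rho_3-3}/l ,
\]
which are the conjectured rates. Here $t\to\infty$ first; we do not treat the joint limits in $t$ and $\e$ that are also proposed there.

A neutral example is the standard cellular flow plus a gradient,
\[
b(x,y)=\big(\sin x\,(\cos y+\alpha),\ -\sin y\cos x\big),\qquad 0\le\alpha<1,\qquad \Lc=\Delta .
\]
In $(0,\pi)^2$ it has the first integral $\sin x\,\sin y\,\tan^\alpha(y/2)$. The edge $e_F$ is the top side. Starting from it, the indices are $1-\alpha$, $(1+\alpha)^{-1}$, $1+\alpha$, $(1-\alpha)^{-1}$. Hence $\theta_1=\alpha/(1-\alpha)$ and $\theta_2=\theta_1+\alpha$, so that
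\[
\Ds^1_\e\sim c_1\,\e^{1/(1-\alpha)},\qquad \Ds^2_\e\sim c_2\,\e^{\alpha+1/(1-\alpha)} .
\]
For $\alpha=0$ this is the square root law in the molecular diffusivity $\e^2$ \cite{Chi,FP,Kor}. For $\alpha>1/2$ transport is slower than molecular diffusion by a power of $\e$. That compressibility can deplete transport was observed in \cite{VA}.

\subsection{Organization of the paper}
Section~\ref{sec:local} states the local estimates. Section~\ref{sec:freq} computes how often the diffusion comes $\e$-close to each edge. Section~\ref{sec:collar} describes the motion at larger distances from a face. Sections~\ref{sec:occ}, \ref{sec:sphere} and \ref{sec:hom} prove Theorems~\ref{th:rule}, \ref{th:main} and \ref{th:diff}, respectively. The local estimates are proved in Sections~\ref{sec:rect} and \ref{sec:llt}, which do not depend on Sections~\ref{sec:freq}--\ref{sec:hom}.

\section{The behavior near a saddle and along a face}\label{sec:local}

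\subsection{Notation}
Put $L=l^2$. The letters $C,c,\delta$ denote positive constants that do not depend on $\e$ and may change from line to line. We use a large constant $K$ and small constants $d_0\gg d_1\gg d_2\gg d_3$. A quantity is $\neglig$ if it is $O(\e^p)$ for every $p$. An event occurs \emph{w.h.p.}\ if its complement has probability $\neglig$, uniformly over the starting points under discussion. Functions $v_\e$ \emph{converge continuously} if $v_\e(\xi_\e)\to v(\xi)$ whenever $\xi_\e\to\xi$.

Fix an admissible network $\Gamma$. At each saddle we take a smooth orientation-preserving chart $[-2,2]^2$, meeting $\Gamma$ only in the axes, in which
\begin{equation}\label{eq:nf}
b=\big(\lambda x(1+xy\,g_1),\ -\rho\lambda y(1+xy\,g_2)\big)
\end{equation}
with $\sup|g_i|$ small. For an edge $e$ we use the chart at its end, rotated by $\pi$ if necessary so that $e$ comes down the positive $y$-axis. The side of a point is then $\sgn x$.

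Let $\Sigma_e=\{y=1,\ |x|\le d_0\}$ and $\Sigma=\bigcup_e\Sigma_e$. Let $\Sigma'$ be the union of the sets $\{|x|=1,\ |y|\le1/2\}$ over all charts. An \emph{arrival} is the first visit to $\Sigma$ after a visit to $\Sigma'$. A \emph{step} is the part of the path between two consecutive arrivals. The arrivals form a Markov chain. We write them as $(e,x)$, or as $(e,\xi)$ with $\xi=x/\e$, and use primes for the next arrival. The \emph{layer} is $\Lambda=\{|\xi|\le L\}\subset\Sigma$.

The \emph{flux} $\pi$ is the mean number of arrivals per unit time for the stationary diffusion. It is a finite invariant measure of the chain, and $\pi_e$ denotes its restriction to $\Sigma_e$. For a face $F$, let $S_F$ be the half of $\Sigma_{e_F}$ on the side of $F$, with coordinate $h=|x|$. Let $\pi_F$ be the restriction of $\pi$ to $S_F$.

For $z=(x,y)$ near the axes, with $s=\sgn x\ne0$, let $G(z)$ be the $x$-coordinate of the point where the orbit of $z$ meets $\Sigma_{e^s}$. The same definition gives a smooth first integral $G$ in a tube around the part of $e^s$ between $\Sigma'$ and $\Sigma_{e^s}$. Put $\varphi(x)=G(x,1)$.

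\begin{lemma}\label{lem:G}
Charts as in \eqref{eq:nf} exist. In them, for $0<|x|\le1$,
\begin{equation}\label{eq:G}
G=s\,c_{e,s}|x|^\rho y\,(1+y\,q),\qquad |(x\partial_x)^i\partial_y^jq|\le C_{ij}|x|^\delta .
\end{equation}
\end{lemma}

\subsection{One step}
In the model case of linear drift and additive noise, a step is approximately
\[
x'=s\,c\,|x+\e\mathcal U|^{\rho}+\e\mathcal N,\qquad s=\sgn(x+\e\mathcal U),
\]
with independent Gaussian $\mathcal U$ and $\mathcal N$. To come from the layer back to the layer at an edge $e_j$ with $r_j<1$, one needs $|x+\e\mathcal U|\lesssim\e^{1/r_j}$. This has probability of order $\e^{1/r_j-1}$, which explains \eqref{eq:arrow}. The following statements are the rigorous counterparts of this picture.

\begin{lemma}\label{lem:off}
Start at $z=(x,y)$ with $\e\le|x|\le d_1$ and $|y|\le3/2$. Put $s=\sgn x$, $h=G(z)$ and $\Delta=\e(1+|h/x|)$. There is an event, on which we call the step \emph{localized}, with the following properties. On this event $x_t$ keeps its sign in the chart, and the next arrival is on $e^s$. The time until then is $\lambda^{-1}\log(1/|x|)+O(1)$, and all but $O(1)$ of it is spent in any given neighborhood of the saddle. For all $n\ge1$,
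\[
\Pp\big(\text{not localized, or }\sup\nolimits_t|G(X_t)-h|>n\Delta\big)\le Ce^{-cn^2}+Ce^{-cx^2/\e^2},
\]
where the supremum is over the step. If $x$, $\e/x$ and $h/x$ tend to $0$, then $(x'-h)/\e$ converges in law to a nondegenerate centered Gaussian variable that depends only on $e^s$.
\end{lemma}

A step from $(e,x)$ with $\e\le|x|\le d_1$ is \emph{regular} if it is localized and satisfies $|G(X_t)-\varphi(x)|\le\kappa|\varphi(x)|$ throughout. All other steps are irregular. We fix $\kappa$ so small that up to $N$ consecutive regular steps end within a factor $2$ of the deterministic prediction, for the length $N$ of any face.

\begin{corollary}\label{cor:step}
Start at $(e,x)$ with $|x|\le d_1$. Put $m=\min(|x|,|\varphi(x)|)/\e$, and let $n\ge1$.
\begin{enumerate}
\item[(a)] W.h.p.\ $e'\in\{e^+,e^-\}$. Moreover,
$\Pp\big(|x'|>C(|x|+n\e)^{\rho}+Cn\e\big)\le Ce^{-cn^2}+\neglig$.
\item[(b)] The step is irregular with probability at most $Ce^{-cm^2}$. Moreover,
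$e^{-2m}\le Ce^{-|\xi|}+C\,\E[e^{-|\xi'|};\,e'=e^{\sgn x}]$.
\item[(c)] For $s=\pm$, we have $\Pp(e'=e^s,\ s\xi'\le-n)\le Ce^{-n}\,\E[e^{-|\xi'|};\,e'=e^s]+\neglig$.
\item[(d)] If $|\xi|>L$, then w.h.p.\ $e'=e^{\sgn x}$ and $x'=\varphi(x)(1+O(L^{-1/3}))+O(\e L^{2/3})$.
\end{enumerate}
Also, the mean exit time from a chart is at most $Cl$ for every starting point.
\end{corollary}

\subsection{From the layer to the layer}
Let $z_e$ be the point $(0,1/2)$ of the edge $e$. We allow it as an additional starting point, with $\xi=0$. For an arrow $a=(e,s,j)$, consider the event that the first $j$ arrivals are on $e_1,\dots,e_j$, and that the $j$-th is the first of them in $\Lambda$. Let $T^a(z,\cdot)$ be the law of the coordinate $\xi'$ of the $j$-th arrival on this event.

\begin{lemma}\label{lem:exc}
Start at $z=(e,\xi)\in\Lambda$ or at $z=z_e$. The limits below are taken as $\e\to0$ with $\xi=\xi_\e$ converging.
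\begin{enumerate}
\item[(i)] Let $j$ be the first index $\ge1$ with $r_j\ge1$. Then $T^a(z,\cdot)$ converges weakly to a measure with an everywhere positive density. The masses of the two limits, for $s=\pm$, add up to $1$. On this event, in probability, the time spent near the end of $e_i$ is $(r_i/\lambda_{e_i}+o(1))\,l$ for $i<j$, and the remaining time is $O(1)$.
\item[(ii)] Let $r_j<1$, and let $\theta$ be the cost of $a$. Then $T^a$ has mass at most $\e^\theta L^C$. For every $c>0$, the measure $\e^{-\theta}e^{-c(s\xi')_+}T^a(z,d\xi')$ has mass at most $Ce^{-|\xi|}+\e^\delta$ and converges weakly. If $r_j>r_i$ for all $1\le i<j$, the limit has an everywhere positive density.
\end{enumerate}
\end{lemma}

We call an arrow \emph{basic} if it is as in (i) or as in the last sentence of (ii). Every arrow can be replaced by a path of basic arrows of the same cost: stop at the first index $i\ge1$ with $r_i\ge\min(r_j,1)$, and repeat.

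\subsection{One loop around a face}
\begin{lemma}\label{lem:loop}
Start on $S_F$ at a level $h\le d_2$ with $\hat h:=P_F(h)\ge K\e$. Let $\Rc$ be the event that the next $N$ steps are regular. On $\Rc$ they end on $S_F$ at a level $h'\in[\hat h/2,2\hat h]$. We have $\Pp(\Rc^c)\le Ce^{-c\hat h^2/\e^2}$ and
\begin{gather*}
|\E[h'-\hat h;\Rc]|\le C\e^2\hat h^{\delta-1}+C\e e^{-c\hat h^2/\e^2},\\
\E[(h'-\hat h)^2;\Rc]\ge c\e^2,\qquad \E[|h'-\hat h|^3;\Rc]\le C\e^3 .
\end{gather*}
If $r_N=1$, there is $v_F>0$ such that $\E[(h'-\hat h)^2;\Rc]=\e^2(v_F+o(1))$ as $h\to0$ and $\e/h\to0$.
\end{lemma}

Consequently, if $V$ is nonnegative, increasing and concave on $[\hat h/2,2\hat h]$, then
\begin{equation}\label{eq:concave}
\E[V(h');\Rc]\le V(\hat h)+CV'(\hat h)\big(\e^2\hat h^{\delta-1}+\e e^{-c\hat h^2/\e^2}\big)-c\e^2\min_{[\hat h/2,2\hat h]}|V''| .
\end{equation}

Finally, the large deviation bound on bounded time intervals gives the following.
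\begin{itemize}
\item[(B)] Let $d>0$ be small and fixed, and start in $\Omega_F$ at distance $d$ from $\Gamma$. Then w.h.p.\ an arrival on $S_F$ occurs within a bounded time, and until then the distance to $\Gamma$ stays in $[d^C,d^c]$.
\end{itemize}
We apply (B) at the first time the distance equals $d$. It shows that w.h.p.\ the distance cannot pass between two well separated fixed scales without an arrival on $S_F$. In particular, a step that starts with $|x|>d_1$ stays w.h.p.\ in its component $\Omega_F$, at a distance at least $c$ from $\Gamma$. This holds however long the step lasts and whatever the flow does inside $\Omega_F$.

\section{The hierarchy of frequencies}\label{sec:freq}

\subsection{Returns to the layer}
\begin{lemma}\label{lem:rec}
From any arrival with $|\xi|\le n$, $n\ge1$, an arrival with $|\xi|\le1$ occurs within $Cn^2$ steps with probability at least $c$.
\end{lemma}

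\begin{proof}
First let $n\e$ be small compared with $d_2$. Call an arrival \emph{low} if $|\xi|\le2K$. By Lemma~\ref{lem:exc}(i) and compactness, it suffices to reach a low arrival.

A step with $m\ge K$ is regular with probability close to $1$. If $m<K$, then either the present arrival is low or, by Lemma~\ref{lem:off}, the next one is low with probability at least $1/2$. Let $F$ be the face along which we start. By \eqref{eq:tight}, with probability at least $c$ we reach within $N+1$ steps either a low arrival, or $S_F$ at a level $h_0\in[K\e,R/4]$ with $R=Cn\e$. For the same reason, from a level $h$ with $P_F(h)<K\e$ a low arrival follows within $N+1$ steps with probability at least $c$.

Run loops from $h_0$ until $P_F(h)<K\e$, or $h\ge R$, or a loop fails to be regular. Put
\[
V(h)=\sqrt{h/R}+\tfrac18(2-K\e/h),
\]
and give $V$ the value $1$ after a failed loop. We have $V\ge0$ on $[K\e/2,\infty)$, $V'\le2h|V''|$ and $|V''|\ge K\e/(4h^3)$. So for $K$ large and $d_2$ small, the last term of \eqref{eq:concave} dominates both the middle term and $\Pp(\Rc^c)$. Since $\hat h\le h$, each loop decreases $\E V$ by at least $c\e^2|V''(\hat h)|\ge c\e^2/R^2$. Hence the mean number of loops is at most $Cn^2$. Since $V(h_0)\le3/4$, we stop with $P_F(h)<K\e$ with probability at least $1/4$. Markov's inequality completes the proof in this case.

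To cover all of $\Sigma$, apply the above to sections of half-length $1/2$, and then take $d_0$ small. Shortening the sections does not increase the number of arrivals, and it preserves those in $\Lambda$.
\end{proof}

Let $T(z,\cdot)$ be the law of the next arrival in $\Lambda$.

\begin{lemma}\label{lem:dec}
For starting points in $\Lambda\cap\Sigma_e$, and for $z_e$, we have
\[
T=T^0+\sum_aT^a+\neglig .
\]
The sum is over the arrows of positive cost from $e$. The kernel $T^0$ charges only heads of zero-cost arrows from $e$, and it converges to the sum of the two limits in Lemma~\ref{lem:exc}(i).
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rec}, the mean number of steps before the return is at most $\e^{-C}$. We may therefore assume that every step obeys the high probability conclusions of Corollary~\ref{cor:step} and of (B).

Let the first arrival be on $e^s$, and let the $j$-th be the first in $\Lambda$. By (c), (d) and (B), arrivals $1,\dots,j-1$ lie on the side $s$ in one component $\Omega_F$, and the last $\min(j-1,N)$ steps obey (d). Suppose the product of the indices $\rho$ over a final stretch of these steps were less than $1$. Then (d) would turn a distance above $\e L$ into a distance much larger than $\e L$, which is impossible. So all these products are at least $1$.

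If $j\le N+1$, this says that $(e,s,j)$ is an arrow. If $j>N+1$, then $r_N\ge1$ implies that all backward products along $F$ ending at the last edge are at least $1$. That edge is then the head of a zero-cost arrow from $e$. The convergence of $T^0$ holds because the two limits in Lemma~\ref{lem:exc}(i) have total mass $1$.
\end{proof}

\subsection{Regeneration}
Let $\tau'$ be the hitting time of $\Sigma'$. The function $u(z)=\Pp_z(X_{\tau'}\in\cdot\,)$ is nonnegative and harmonic off $\Sigma'$. Let $\phi^t$ be the flow of $b$. Then $(t,\zeta)\mapsto u(\phi^t(0,1)+\e\zeta)$ solves a backward parabolic equation whose coefficients are bounded and elliptic uniformly in $\e$ on bounded cylinders. The Harnack inequality \cite{KS} gives $p_0>0$ such that
\[
\Pp_z(X_{\tau'}\in\cdot\,)\ge2p_0\,\Pp_{z_e}(X_{\tau'}\in\cdot\,),\qquad z=(e,\xi),\quad|\xi|\le2 .
\]
Fix a continuous function $0\le p(\xi)\le p_0$ that equals $p_0$ on $[-1,1]$ and vanishes off $[-2,2]$. We split the chain as in \cite{Num}. At an arrival $(e,\xi)$ it \emph{regenerates at $e$} with probability $p(\xi)$, and then $X_{\tau'}$ is distributed as if the process had started from $z_e$. The chain on $\Lambda$ killed at regeneration has the kernel
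\[
\tilde T(z,\cdot)=T(z,\cdot)-p(\xi)T(z_e,\cdot).
\]
Define $\tilde T^0$ and $\tilde T^a$ in the same way. Each lies between the corresponding original kernel and half of it, and inherits its convergence properties. Put $\Gs=\sum_{n\ge0}\tilde T^n$. By Lemma~\ref{lem:rec},
\begin{equation}\label{eq:green}
\Gs\mathbf 1_{\{|\xi|\le n\}}\le Cn^2,\qquad n\ge1.
\end{equation}

\begin{proposition}\label{prop:green}
Let $f\not\equiv0$ be a continuous function of $\xi$ on an edge $e_*$, with $0\le f\le Ce^{-|\xi|}$. Then $\Gs f\le C$, and for every edge $e$,
\[
\int T(z_e,dz)\,\Gs f(z)=\e^{\omega(e,e_*)}\big(c_e(f)+o(1)\big).
\]
Here $c_e(f)>0$ for $e\ne e_*$. Whether $c_{e_*}(f)$ is positive does not depend on $f$.
\end{proposition}

\begin{proof}
Write $\omega(e)=\omega(e,e_*)$, $u=\Gs f$ and $v(e,\xi)=\e^{-\omega(e)}u(e,\xi)$. An arrow $e\to e'$ of cost $\theta$ satisfies $\omega(e)\le\theta+\omega(e')$. Call it \emph{efficient} if $\theta>0$ and equality holds.

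Expand $u$ according to the number of steps of positive cost. Each stretch of zero-cost steps contributes an operator of norm at most $L^C$, by \eqref{eq:green}, and does not decrease $\omega$. Each step of cost $\theta>0$ contributes at most $\e^\theta L^C$. The remainder after a large fixed number of the latter is smaller than all the powers $\e^{\omega(e)}$. Hence $v\le L^C$.

The equation $u=f+\tilde Tu$ now gives
\begin{equation}\label{eq:v}
v=\Phi+\tilde T^{=}v+O(\e^\delta),\qquad \Phi=f+\sum_{a\text{ efficient}}\e^{-\theta_a}\tilde T^av ,
\end{equation}
where $\tilde T^=$ is the part of $\tilde T^0$ that preserves $\omega$. We prove three claims by induction over the finitely many values of $\omega(e)$.
\begin{enumerate}
\item[(1)] $\Phi(e,\xi)\le Ce^{-c|\xi|}+\e^\delta$, and $\Phi$ converges continuously.
\item[(2)] $v(e,\cdot)\le C$, and $v$ converges continuously.
\item[(3)] If $e$ is the head of an efficient arrow with side $s$, then $v(e,\xi)\le Ce^{-c(s\xi)_+}+\e^\delta$.
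\end{enumerate}

Efficient arrows strictly decrease $\omega$. So (1) follows from Lemma~\ref{lem:exc}(ii) and from (2), (3) at lower levels. The term $\e^\delta$ in (3) is integrated against a mass at most $L^C$, and is harmless.

By \eqref{eq:v} and \eqref{eq:green}, $v=\sum_n(\tilde T^=)^n\Phi+O(\e^\delta)$ and $v\le C$. Each term of the series converges continuously. The terms with $n\ge n_0$ add up to at most $C\tilde T^{n_0}1+o(1)$. For bounded $\xi$ we have $\lim_{n_0}\limsup_\e\tilde T^{n_0}1=0$. Indeed, the position after any fixed number of steps is tight as $\e\to0$, so Lemma~\ref{lem:rec} can be applied repeatedly. This proves (2).

For (3), let $(e_0,s,j)$ be the efficient arrow, so that $e=e_j$ and $r_j<1$. Let $k>j$ be the first index with $r_k>r_j$. It exists because $r_N\ge1$. Then $(e_0,s,k)$ is an arrow, and it is strictly cheaper than $(e_0,s,j)$. Therefore $\omega(e_k)>\omega(e_j)$.

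Take an index $j\le i<k$ with $r_i=r_j$ and $\omega(e_i)=\omega(e_j)$. Start at $(e_i,\xi)\in\Lambda$ with $s\xi$ large. Outside an event of probability $Ce^{-c\xi^2}$, the steps up to $e_{k-1}$ are regular and the arrival on $e_k$ is in $\Lambda$. The next visit to $\Lambda$ is then on $e_k$, which $\tilde T^=$ ignores, or at a point $(e_{i'},\xi')$ with $i<i'<k$, $r_{i'}=r_j$ and $s\xi'\ge c\,s\xi$. Now (3) follows from \eqref{eq:v}, (1) and (2) by downward induction on $i$.

The same decomposition of the first step, started from $z_e$, gives the limit $c_e(f)$. Along a cheapest path of basic arrows from $e$ to $e_*$, all limit kernels have positive densities. Hence $c_e(f)>0$ for $e\ne e_*$. Likewise, $c_{e_*}(f)>0$ if and only if $e_*$ lies on a cycle of zero-cost arrows.
\end{proof}

Let $w_e=\pi_e(p)$ be the frequency of regenerations at $e$. Let $q(e,e')$ be the probability that the regeneration following one at $e$ takes place at $e'$.

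\begin{corollary}\label{cor:flux}
\begin{enumerate}
\item For $e\ne e'$, we have $q(e,e')\sim c_{e,e'}\,\e^{\omega(e,e')}$ with $c_{e,e'}>0$.
\item There are $Z_\e>0$ and $c_e>0$ such that $w_e\sim c_eZ_\e\e^{W(e)}$ for all $e$.
\item In the coordinate $\xi$, the measure $\pi_e/w_e$ converges vaguely to a measure $\pi_e^\infty$ of full support.
\item For all $e$, we have $\pi_e(e^{-|\xi|})\le Cw_e$ and $\pi(\Sigma)\le\e^{-C}w_e$. If $e$ belongs to a face $F$, then $w_e\le Cw_{e_F}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is Proposition~\ref{prop:green} with $f=p$. On $\Lambda$ we have $\pi=\pi\tilde T+\sum_ew_eT(z_e,\cdot)$, hence
\begin{equation}\label{eq:pi}
\pi=\sum_ew_e\,T(z_e,\cdot)\,\Gs .
\end{equation}
In particular $w=wq$. By the Markov chain tree formula \cite[Chapter 6, Lemma 3.1]{FW}, $w_e$ is proportional to the sum of the products $\prod q(e',e'')$ over the trees directed towards $e$. This gives (2).

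Since $w_eq(e,e_*)\le w_{e_*}$, each ratio $w_e\e^{\omega(e,e_*)}/w_{e_*}$ is bounded, and by (2) it converges. So \eqref{eq:pi} and Proposition~\ref{prop:green} show that $\pi_{e_*}(f)/w_{e_*}$ converges. The limit is $1$ for $f=p$, so it is positive for every $f$ in the proposition. This gives (3), and the first bound of (4) inside $\Lambda$.

Lemma~\ref{lem:rec} and (2) give the second bound of (4), which in turn gives the first one outside $\Lambda$. The last claim holds because $\omega(e,e_F)=0$ by \eqref{eq:tight}.
\end{proof}

\section{The flux away from the layer}\label{sec:collar}

Fix a face $F$ with side $s$ and lane $e_0=e_F,e_1,\dots,e_N=e_F$. Write $w=w_{e_F}$. By Corollary~\ref{cor:flux}(4), events of probability $\neglig$ per step have flux $\neglig w$.

The measure $\pi_F$ is invariant for the chain of returns to $S_F$. We declare $\Rc$ empty when $P_F(h)<K\e$. Let $\iota$ be the flux of returns to $S_F$ that start at a level $h\le d_2$ and for which $\Rc$ does not occur. By (B), returns that start above $d_2$ end above $d_3$ w.h.p. So for every $0\le f\le1$ that is constant on $[d_3,\infty)$,
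\begin{equation}\label{eq:id}
\int_{h\le d_2}\big(f(h)-\E_h[f(h');\Rc]\big)\,\pi_F(dh)=\iota(f)+\neglig w .
\end{equation}

\begin{lemma}\label{lem:inflow}
For all $n\ge0$, we have $\iota(h\ge n\e)\le Ce^{-cn}w+\neglig w$.
\end{lemma}

\begin{proof}
Levels up to $2K\e$ carry a flux at most $Cw$. Levels above $d_3$ carry a flux $\neglig w$. Indeed, if $P_F(h)\ge\e L$ at the start, then $\Rc$ occurs w.h.p., and otherwise (B) applies.

Consider a return counted by $\iota$ that ends at a level in $[n\e,d_3]$, with $n>2K$. One of its last $N$ steps is irregular. Let the last irregular step end at $(e_i,x')$, with $1\le i\le N$, and put $r=r_N/r_i$. By \eqref{eq:tight}, $r\ge1$ and $\rho_{e_{i-1}}r\ge1$. The later steps are regular, so
\begin{equation}\label{eq:big}
sx'\ge c(n\e)^{1/r}\ge cn\e .
\end{equation}
Up to a flux $\neglig w$, this step starts with $|x|\le d_1$ on one of the two edges that end where $e_i$ begins.

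Suppose it starts on the edge $\tilde e\ne e_{i-1}$. Then $e_i=\tilde e^{\,-s}$. By Corollary~\ref{cor:step}(c) and the invariance of $\pi$, the flux of such steps is at most $Ce^{-cn}\pi_{e_i}(e^{-|\xi|})$.

Suppose it starts on $e_{i-1}$ with $sx>0$, and let $c_1$ be small. If $m\ge c_1n$, the step is irregular with probability at most $Ce^{-cm^2}$. If $m<c_1n$, then \eqref{eq:big} has probability at most $Ce^{-cn^2}+\neglig$. This follows from Corollary~\ref{cor:step}(a) when $|\xi|\le c_1n$, and from Lemma~\ref{lem:off} otherwise. In both cases the probability is at most $Ce^{-n}e^{-2m}+\neglig$. If $sx\le0$, the same bound holds with $|\xi|$ in place of $m$, since a localized step cannot reach $e_i$. By Corollary~\ref{cor:step}(b), the flux of these steps is at most $Ce^{-n}(\pi_{e_{i-1}}+\pi_{e_i})(e^{-|\xi|})$.

It remains to apply Corollary~\ref{cor:flux}(4).
\end{proof}

\begin{lemma}\label{lem:apriori}
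We have $\int_{h\le d_3}|D|\,d\pi_F\le C\e w$. If $F$ is weak or neutral, then also
\begin{equation}\label{eq:linear}
\pi_F(h\le a)\le Caw/\e,\qquad \e\le a\le d_3/2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $2K\e\le a\le d_3/2$. Let $\Psi$ increase smoothly from $0$ to $1$, with $\Psi'>0$ on $[1/4,4]$. With $\delta$ as in \eqref{eq:concave}, define $V$ by $V(0)=0$ and $V'(h)=1-h^{\delta/2}-\frac12\Psi(h/a)$. Then $\frac14\le V'\le1$ on $[0,2d_2]$.

Use $f(h)=V(h\wedge d_3)$ in \eqref{eq:id}. The right side is at most $C\e w$ by Lemma~\ref{lem:inflow}. The integrand is nonnegative for $h\ge d_3$. If $h\le d_3$ and $\hat h<K\e$, it equals $V(h)\ge|D|/4$. In the remaining case, $|V''|\ge ch^{\delta/2-1}$ absorbs the term $\e^2\hat h^{\delta-1}$ in \eqref{eq:concave}, and the integrand is at least
\[
\tfrac14|D(h)|+c\,\frac{\e^2}{a}\mathbf 1_{\{a/2\le\hat h\le2a\}}-C\e e^{-c\hat h^2/\e^2}.
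\]
The next return is at a level at most $2\hat h$ with probability at least $1/2$. By invariance, the integral of the last term is therefore at most $C\e\,\pi_F(e^{-|\xi|})\le C\e w$. This proves the first claim.

For weak and neutral faces $\hat h\sim h$, and we also obtain $\pi_F([a,2a])\le Caw/\e$. Summing over dyadic scales gives \eqref{eq:linear}.
\end{proof}

For a weak face, choose $h_F=c\,\e^{2/(2+\gamma)}l^{-k/(2+\gamma)}$ with $c$ such that $h_F|D(h_F)|\sim\e^2$. For a neutral face put $h_F=1$. Fix a smooth $\psi\ge0$ supported in $[1/2,4]$, positive on $[1,2]$, with $\int\psi=1$. The normalized density of the flux at the scale $a$ is
\[
J(a)=\frac{\e}{aw}\int\psi(h/a)\,\pi_F(dh).
\]

\begin{proposition}\label{prop:flat}
Let $F$ be weak or neutral. There is $j_F\in(0,\infty)$ such that $J(a)\to j_F$ as $\e\to0$, $a/\e\to\infty$ and $a/h_F\to0$. If $F$ is weak, then in the coordinate $t=h/h_F$,
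\[
\frac{\e}{h_Fw}\,\pi_F\big|_{h\le d_3}\ \longrightarrow\ j_F\exp\Big(-\frac{2t^{2+\gamma}}{(2+\gamma)v_F}\Big)dt\qquad\text{weakly.}
\]
\end{proposition}

\begin{proof}
Let $|f^{(i)}(h)|\le Ch^{1-i}$ for $0\le i\le3$. For $h\le Ch_F$ we have $|D|\le C\e^2/h$. So Taylor's formula and Lemma~\ref{lem:loop} give
\begin{equation}\label{eq:taylor}
\E_h[f(h');\Rc]-f(h)=Df'+\tfrac12v_F\e^2f''+O\big(\e^2h^{\delta-1}+he^{-ch^2/\e^2}\big)+o(\e^2/h).
\end{equation}
The last term refers to $h\to0$ and $\e/h\to0$. It is absent if $f''$ vanishes on $[h/4,4h]$. If $f$ is constant on that interval, only the exponential term remains.

\emph{Existence of $j_F$.} For $a<a'$, take $f$ vanishing near $0$, with
\[
f''(h)=\psi(h/a)/a-\psi(h/a')/a' .
\]
Then $0\le f'\le1$, $f=0$ below $a/2$, and $f$ is constant above $4a'$. Insert \eqref{eq:taylor} in \eqref{eq:id} and divide by $\e w$. Estimate the error terms on dyadic intervals using \eqref{eq:linear}, and use Lemma~\ref{lem:inflow}. We obtain
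\[
|J(a)-J(a')|\le C(a'/h_F)^2+C(a')^\delta+Ce^{-ca/\e}+o(1),
\]
where $o(1)$ refers to $\e\to0$, $a/\e\to\infty$ and $a'\to0$. For fixed $n$, $J(n\e)$ converges as $\e\to0$ by Corollary~\ref{cor:flux}(3). These limits form a Cauchy sequence in $n$. Its limit $j_F\ge0$ has the stated property.

\emph{Positivity.} Let $R\ge K$ be a large constant. Put $V(\xi)=(\xi+R^2/\xi-3R)_+$ for $\xi\ge R$, and $V=0$ below $R$. Let $\Theta$ be smooth and nondecreasing, with $\Theta(t)=t$ for $t\le1$ and $\Theta$ constant for $t\ge2$. For a fixed $n\gg R$, take $f(h)=\e n\,\Theta(V(h/\e)/n)$. Since $\iota(f)\ge0$, identity \eqref{eq:id} shows that the integral of $\e^{-1}(\E_h[f(h');\Rc]-f(h))$ is at most $o(w)$.

Write $\xi=h/\e$. Where $V(\xi)=0$, this integrand is nonnegative. Where $V(\xi)>0$ and $\xi\le n/4$, Lemma~\ref{lem:loop} bounds it below by $cR^2\xi^{-3}-C\xi e^{-c\xi^2}-o(1)$. For $R$ large this is at least $c'R^2\xi^{-3}-o(1)$. On $[n/4,16n]$ the integrand is at least $-C/n-o(1)$, and beyond $16n$ it is at least $-Cne^{-c\xi^2}$. Letting $\e\to0$, we get
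\[
c\,\pi_F^\infty([3R,4R])\le\frac Cn\,\pi_F^\infty([n/4,16n])+Ce^{-n},
\]
where $\pi^\infty_F$ is the part of $\pi_{e_F}^\infty$ on the side $s$. The left side is positive. The upper limit of the right side as $n\to\infty$ is at most $Cj_F$. Hence $j_F>0$.

\emph{The weak case.} By Lemma~\ref{lem:apriori}, the rescaled measures give a mass at most $Ct+o(1)$ to $[0,t]$, and at most $C/t$ to $[t,\infty)$ for $t\ge1$. So they are tight, and no limit point $\nu$ has an atom at $0$. Take $f(h)=h_Fg(h/h_F)$, where $g$ vanishes near $0$ and $g'\in C_c^\infty(0,\infty)$. By linearity, \eqref{eq:id} and \eqref{eq:taylor} apply, and they give
\[
\int\big(\tfrac12v_Fg''-t^{1+\gamma}g'\big)\,d\nu=0 .
\]
So $\nu$ is a multiple of the stated density. The first part identifies the multiple as $j_F$.
\end{proof}

\section{The invariant distribution near an attractor}\label{sec:occ}

\subsection{Away from the networks}
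\begin{lemma}\label{lem:lyap}
Let $\Kc$ be a compact, invariant, asymptotically stable set with a neighborhood $U$. If $Q$ is a compact subset of the basin that is disjoint from $\Kc$, then $\mu_\e(Q)\le C\e^2\mu_\e(U)$.
\end{lemma}

\begin{proof}
By \cite{Wil}, the basin carries a smooth proper function $V\ge0$ that vanishes exactly on $\Kc$ and satisfies $b\cdot\nabla V<0$ elsewhere. Let $\chi\ge0$ be smooth, nonincreasing and compactly supported on $[0,\infty)$, with $\chi=1$ on $V(Q)$. Let $f'=\chi$. Integrate the generator applied to $f(V)$ against $\mu_\e$, and use $\chi'\le0$. This gives
\[
\int\chi(V)\big(|b\cdot\nabla V|-C\e^2\big)\,d\mu_\e\le0 .
\]
For small $\e$ the integrand is nonnegative off $U$, and it is at least $c$ on $Q$.
\end{proof}

Let $A$ be a period annulus of an admissible attractor, with any centers at its ends adjoined. Let $H$ be a smooth first integral on $A$ whose only critical points are nondegenerate extrema at those centers. With $t$ denoting time along the orbits, put
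\begin{equation}\label{eq:mA}
m_A=\frac1{\bar a(H)}\exp\Big(\int^H\frac{\bar\beta}{\bar a}\Big)\,dH\,dt,\qquad
\bar a=\oint\tfrac12|\sigma^*\nabla H|^2dt,\qquad\bar\beta=\oint\Lc H\,dt .
\end{equation}

\begin{lemma}\label{lem:annulus}
Let $A_0\subset A$ be the closed ring between two closed orbits. Then $\mu_\e/\mu_\e(A_0)$ converges vaguely on $A$ to $m_A/m_A(A_0)$.
\end{lemma}

\begin{proof}
Let $\chi(H)$ be smooth and compactly supported in $A$, and let $f'=\chi$. Closed orbits in $A$ separate $M$, so $f(H)$ extends by constants to a smooth function on $M$. Invariance of $\mu_\e$ gives the exact identity
\begin{equation}\label{eq:exact}
\int\big(\chi(H)\Lc H+\tfrac12\chi'(H)|\sigma^*\nabla H|^2\big)\,d\mu_\e=0 .
\end{equation}
Take $\chi\ge0$ with $\chi'\ge C\chi$ to the left of $H(A_0)$ and $\chi=0$ to the right of it, and then the mirror image of this choice. This bounds the mass of every compact ring by a constant times $\mu_\e(A_0)$.

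Near a center we may assume that $H$ has the minimum value $0$. There $\Lc H\ge c$ and $|\nabla H|^2\le CH$. Taking $\chi=1$ on $[0,d]$ and $\chi=0$ beyond $2d$, we get $\mu_\e(H\le d)\le C\mu_\e(d\le H\le2d)$ for all small $d$. Hence the family is locally bounded on $A$, and no limit point has an atom at a center.

Every limit point is invariant under the flow, so it has the form $n(dH)\,dt$. By \eqref{eq:exact}, $(\bar an)'=\bar\beta n$ in the sense of distributions. This determines $n$ up to a constant.
\end{proof}

\subsection{Near a network}
Let $\Gamma$ be a network of $\Kc$, and let $\Gamma_d$ be its $d$-neighborhood, with $d$ small. Let $\tau$ be the time of the next arrival on $S=\bigcup_FS_F$. The cycle formula for invariant measures \cite[Section 4.4]{Kha} gives
\[
\mu_\e=\sum_F\mu^F,\qquad\mu^F(g)=\int\pi_F(dh)\ \E_h\int_0^\tau g(X_t)\,dt .
\]

\begin{lemma}\label{lem:occ}
Let $w=w_{e_F}$.
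\begin{enumerate}
\item If $F$ is strong or weak, then $\mu^F/(w\,n_F)$ converges weakly on $\Gamma_d$ to a nonzero measure carried by the saddles.
\item If $F$ is neutral, then $\lim_{d\to0}\limsup_{\e\to0}\e\mu^F(\Gamma_d)/w=0$. On the adjacent annulus $A$, the measure $\e\mu_\e/w$ converges vaguely to a positive multiple of $m_A$. The measure $m_A$ is finite near $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
From any point of $\Gamma_d$, an arrival on $S$ occurs within time $Cl$ with probability at least $c$. To see this, note first that some arrival occurs within time $Cl$, by the exit time bound in Corollary~\ref{cor:step}. As in the proof of Lemma~\ref{lem:rec}, the chain then follows its lane until it reaches $S$ or a low arrival. From a low arrival it follows basic zero-cost arrows to $S$ with probability at least $c$, by Lemma~\ref{lem:exc}(i).

So the time spent in $\Gamma_d$ before $\tau$ has a second moment at most $Cl^2$, uniformly in the starting point. By (B), starting levels above $d_3$ contribute only $\neglig w$ to $\mu^F(\Gamma_d)$.

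Let $F$ be strong. Then $|D|\ge ch$. By Lemma~\ref{lem:apriori} and Corollary~\ref{cor:flux}(3), the measure $\pi_F/w$, restricted to $h\le d_3$, converges weakly in the coordinate $\xi$. For a bounded starting value of $\xi$, Lemma~\ref{lem:exc}(i) shows that the successive visits to $\Lambda$ converge in law. It also shows that the corresponding times near the saddles, divided by $l$, converge. By \eqref{eq:tight}, every arrival on $S$ along the way is one of these visits, with probability tending to $1$. The moment bound gives uniform integrability. So $l^{-1}\E_h\int_0^\tau g$ converges continuously and boundedly to a positive combination of values of $g$ at the saddles. This proves (1) for strong faces.

Let $F$ be weak. By Proposition~\ref{prop:flat}, the total flux is asymptotic to $c\,wh_F/\e$ and is concentrated at levels of order $h_F\gg\e L$. From such a level the loop is regular w.h.p. It spends the time $(r_i/\lambda_{e_i})\log(1/h_F)+O(1)$ near its $i$-th saddle. Since $lh_F/\e$ is a constant multiple of $n_F$, (1) follows.

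Let $F$ be neutral. The mean time in $\Gamma_d$ before $\tau$ is at most $Cl$ for $h\le\e L$, and at most $C\log(1/h)$ for $\e L\le h\le d^c$. For larger $h$ it is $\neglig$, by (B). So \eqref{eq:linear} gives
\[
\mu^F(\Gamma_d)\le Cd^c\log(1/d)\,w/\e+CLlw,
\]
which proves the first claim of (2).

Let $H$ be the first integral that equals $h$ on $S_F$. Let $\chi\ge0$ be smooth, supported in a flow box away from $S_F$, and with time integral $1$ along each closed orbit near $F$. For a small fixed $a$, put $g_a=\psi(H/a)\chi$. By (B), other faces and levels far from $a$ contribute $\neglig w$ to $\mu_\e(g_a)$. For the remaining levels, $\E_h\int_0^\tau g_a\to\psi(h/a)$ uniformly. Hence
\[
\e\mu_\e(g_a)/w=aJ(a)+o(1).
\]
On the other hand, $\mu_\e(g_a)/\mu_\e(A_0)$ has a positive limit by Lemma~\ref{lem:annulus}. By Proposition~\ref{prop:flat}, the upper and lower limits of $\e\mu_\e(A_0)/w$ are therefore positive and finite, and their ratio is bounded by a quantity that tends to $1$ as $a\to0$. They do not depend on $a$, so they coincide. This proves the second claim.

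By (B), the other faces contribute $\neglig w$ to compact subsets of $A\cap\Gamma_d$. So the first claim implies the third.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rule}]
Let $F$ and $F'$ be the two ends of an annulus. Lemma~\ref{lem:occ}(2), applied at both ends, gives $w_{e_F}\sim c\,w_{e_{F'}}$ with $c>0$. Combining this with Corollary~\ref{cor:flux}(2), we find one function $Z_\e$ such that $w_{e_F}\sim c_FZ_\e\e^{W(e_F)}$ for all faces of all networks of $\Kc$.

Split a continuous function on $\overline U$ into three parts. The first is supported in the sets $\Gamma_d$, the second in compact subsets of the annuli, and the third away from $\Kc$. Apply Lemmas~\ref{lem:occ}, \ref{lem:annulus} and \ref{lem:lyap}, and let $d\to0$. This gives, in the weak sense,
\begin{equation}\label{eq:sum}
\mu_\e|_U=Z_\e\sum_F\e^{W(e_F)}n_F(\e)\big(\nu_F+o(1)\big)+o(\mu_\e(U)),
\end{equation}
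with $\nu_F$ as in the theorem. An annulus with two neutral ends is shared equally between them. Each weight is a power of $\e$ times a power of $l$, so it remains to normalize.
\end{proof}

\section{Analytic flows on the sphere}\label{sec:sphere}

We use the following classical facts about an analytic field on $S^2$ with nondegenerate zeros. Each zero is a hyperbolic saddle, a sink, a source or a center; sinks and sources may be weak foci. By the Poincar\'e--Lyapunov theorem, a center has an analytic first integral with a nondegenerate minimum. The return map of a closed orbit is analytic.

The return map $P$ of a polycycle of hyperbolic saddles has a Dulac series, and $P$ is the identity if the series is trivial \cite{Dul,Ily}; see also \cite[Section 24]{IY}. Thus exactly one of the following holds as $h\to0$:
\begin{itemize}
\item $P(h)\sim ch^r$, with $(c,r)\ne(1,1)$;
\item $P(h)-h\sim c\,h^{1+\gamma}\log^k(1/h)$, with $c\ne0$, $\gamma>0$ and an integer $k\ge0$;
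\item $P$ is the identity.
\end{itemize}
This alternative is unaffected by a smooth change of the transversal to a given edge, or of the coordinate on it. It follows that there are finitely many limit cycles \cite{Ily}. Each end of a maximal period annulus is a center or a polycycle, by the description of limit periodic sets in \cite[Chapter 2]{Rou}. In particular there are finitely many such annuli.

The quasipotential is continuous. It vanishes between any two orbits of an annulus, since one can cross the annulus arbitrarily slowly. So the closure of an annulus lies in one class. By the Poincar\'e--Bendixson theorem, all limit sets lie in finitely many classes $\Kc_1,\dots,\Kc_m$.

\begin{lemma}\label{lem:class}
Every stable class is a sink, an attracting limit cycle, or an admissible attractor.
\end{lemma}

\begin{proof}
A stable class $\Kc$ contains the forward orbits of its points. It also contains every orbit whose $\alpha$-limit set meets $\Kc$. A closed curve transversal to $b$ separates the sphere, and crossing it against the flow has a positive cost. So $\Kc$ meets no such curve.

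An orbit that tends, in either time direction, to a sink or a source, or spirals to a cycle or a polycycle, crosses a closed transversal. Hence $\Kc$ contains no source, and no cycle or polycycle that repels on one side. If $\Kc$ contains a sink or an attracting limit cycle, it coincides with it.

In the remaining case, every unstable separatrix of a saddle of $\Kc$ must end at a saddle of $\Kc$. These saddles have equally many stable and unstable separatrices, so all their stable separatrices are used. Thus they form networks. No face is repelling, so each face is strong, weak or neutral. The annulus adjacent to a neutral face or a center of $\Kc$ lies in $\Kc$, together with its other end.

Start from any limit set in $\Kc$, and collect all networks, annuli and centers connected to it in this way. The union is a connected subset of $\Kc$ bounded only by attracting faces. It is therefore the whole sphere, or the intersection of a nested family of trapping regions bounded by closed transversals. So it is asymptotically stable and equals $\Kc$.
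\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemma~\ref{lem:lyap}, every limit point of $\mu_\e(\,\cdot\mid U)$ is an invariant measure of the flow carried by $\Kc$. This settles (1) for sinks and limit cycles. An admissible attractor without saddles is one annulus with two centers, and Lemma~\ref{lem:annulus} applies. All other cases are covered by Theorem~\ref{th:rule}.

For (2), let $\Wc(\Kc_i)$ be the minimum of $\sum\Vc(\Kc_j,\Kc_{j'})$ over the trees on $\{1,\dots,m\}$ directed towards $i$. By \cite[Chapter 6, Section 4]{FW}, $\mu_\e$ concentrates near the classes that minimize $\Wc$, and these classes are stable. With (1), this gives the first assertion, and it gives convergence whenever the minimizer is unique. Uniqueness is an open condition, since $\Wc$ depends continuously on the principal part of $\Lc$.

To prove density, let $\Kc_1$ be a minimizer. Let $0\le\chi\le1$ be smooth, compactly supported in the basin of $\Kc_1$, and equal to $1$ near $\Kc_1$. Replace $\Lc$ by $(1-\kappa\chi)\Lc$ with $\kappa>0$ small. No action decreases.

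For $i\ne1$, every tree directed towards $i$ contains an arrow out of $\Kc_1$. Every path realizing it spends an action at least $c>0$ in $\{\chi=1\}$. So $\Wc(\Kc_i)$ increases by at least $c\kappa$.

On the other hand, $\Wc(\Kc_1)$ does not increase. Indeed, take nearly optimal paths for an optimal tree directed towards $1$. If one of them meets the support of $\chi$, cut it there, continue it along the flow to $\Kc_1$, and redirect its arrow to $1$. The result is again a tree directed towards $1$, and its cost is unaffected by the perturbation. Thus $\Kc_1$ becomes the unique minimizer.
\end{proof}

\section{Homogenization}\label{sec:hom}

\begin{proof}[Proof of Theorem~\ref{th:diff}]
Scale the grid to have unit cells. On every torus $\R^2/(2m\Z\times2\Z)$ it is an admissible network. The construction of the charts in Section~\ref{sec:rect} respects the reflections, so we make all choices symmetrically. Edges then come in four types, and the chain $q$ projects to a chain on the types. Denote the type of $e_F$ by $0$.

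Work on $\R^2/(2\Z)^2$. There is only one stable class, so $\mu_\e(U)\to1$, and \eqref{eq:sum} gives $w_0\sim c/n_F$. Every type has a zero-cost arrow to type $0$. So the tree formula gives $w_e\sim c_e\,\e^{\omega(e_F,e)}/n_F$.

We treat $\Ds^1_\e$. Let $*$ be a vertical type with $\omega(e_F,*)=\theta_1$, and let $\dagger$ be the other vertical type. The edges of type $*$ fill every second vertical line. Call these the $*$-lines. In the plane, the horizontal displacements between consecutive regenerations of type $*$ are independent copies of a symmetric random variable $Y\in2\Z$. Such regenerations have frequency $2w_*$, so
\[
\Ds^1_\e=2w_*\,\E Y^2 .
\]
It remains to show that $\E Y^2$ has a positive limit.

\emph{Convergence in law.} The law of $Y$ modulo $2m$ is given by absorption probabilities of the chain $q$ on the torus $\R^2/(2m\Z\times2\Z)$. These are ratios of sums of products of off-diagonal entries of $q$ \cite[Chapter 6, Lemma 3.3]{FW}. By Corollary~\ref{cor:flux}(1), they converge for every $m$.

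\emph{Fourth moments.} Let $\chi=e^{-|\xi|}$ on edges of type $*$, and $\chi=0$ on the others. By Proposition~\ref{prop:green}, the expected sum of $\chi$ over the arrivals up to the next regeneration is bounded, for any start. After a regeneration of a type other than $*$, it is at most a constant times the probability that the next regeneration has type $*$. So the expected sum of $\chi$ up to the next regeneration of type $*$ is bounded, uniformly in the start.

Let $Y_i$ be the number of $*$-lines touched during a step from the arrival $z_i$ to the arrival $z_{i+1}$. W.h.p.\ $Y_i\le1$. Also, $Y_i$ has uniformly exponential tails, because from any point of the grid an arrival occurs within a bounded distance with probability at least $1/2$.

Up to probability $\neglig$, a $*$-line can be touched in two ways. If $z_i$ is on an edge of type $*$, touching it requires a step that is not localized. This has probability at most $C\chi(z_i)$. If the outgoing edges have type $*$, then after touching them the process arrives with $|\xi'|\le C$ with probability at least $c$, by Lemma~\ref{lem:off} and \eqref{eq:y}. Hence
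\[
\E[Y_i^4\mid z_i]\le C\chi(z_i)+C\,\E[\chi(z_{i+1})\mid z_i]+\neglig .
\]
The mean number of steps before a regeneration of type $*$ is at most $\e^{-C}$. So $\E\sum_iY_i^4\le C$ for any start, where the sum runs up to that regeneration. Expanding the fourth power and using the Markov property gives $\E(\sum_iY_i)^4\le C$. Since $|Y|\le C+2\sum_iY_i$, we get $\E Y^4\le C$. Therefore $Y$ converges in law, and $\E Y^2$ converges.

\emph{Positivity.} After a regeneration of type $\dagger$, by symmetry, the next one of type $*$ lies on any prescribed $*$-line with probability at most $1/2$. So it suffices to show that, starting from $*$, the type $\dagger$ comes before the next $*$ with probability at least $c$.

If $*=0$, then $\omega(e_F,\dagger)\le\theta_1=0$, so $q(*,\dagger)\ge c$. Otherwise $q(*,0)\ge c$, which settles the case $\dagger=0$. In the remaining case, each excursion from $0$ begins with $\dagger$ with probability $q(0,\dagger)\ge c\e^{\theta_1}$. It contains $*$ with probability at most $w_*/w_0\le C\e^{\theta_1}$. This gives the claim. Hence $\Pp(Y\ne0)\ge c$.
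\end{proof}

\section{Proofs in rectified coordinates}\label{sec:rect}

\subsection{Proof of Lemma~\ref{lem:G}}
Straighten the stable and unstable manifolds, and linearize the one-dimensional flows on them. Then $b=(xA_1,-yA_2)$ with $A_1(x,0)=\lambda$ and $A_2(0,y)=\rho\lambda$. Replace $x$ by $xe^{f(y)}$, where $f(0)=0$ and $f'(y)=(A_1(0,y)-\lambda)/(\rho\lambda y)$. Make the analogous change in $y$. After these changes $A_1-\lambda$ and $A_2-\rho\lambda$ vanish on both axes, which gives \eqref{eq:nf}. A dilation makes the $g_i$ small.

After a time change, $\dot x=x$ and $\dot y=-\rho y(1+xy\,g)$ with $g$ smooth and small. Start at $(e^u,y)$ with $u\le0$. Put $Y(t)=e^{\rho t}y(t)$ and $k(t)=e^{u+(1-\rho)t}$. Then
\[
\dot Y=-\rho\,Y^2k(t)\,g(e^{u+t},Ye^{-\rho t}),\qquad0\le t\le-u .
\]
The right side and all its derivatives in $(u,Y)$ are $O(k(t))$. For $\delta<\min(1,\rho)$ we have $\int_0^{-u}k\,dt\le Ce^{\delta u}$, and $k(-u)=e^{\rho u}$. By Gronwall's inequality, all derivatives of $Y$ in $(u,y)$ are bounded. So $I=\int_0^{-u}kg\,dt$ and all its derivatives in $(u,y)$ are $O(e^{\delta u})$.

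Integrating the equation for $1/Y$, we see that the orbit meets $\{x=1\}$ at the height $x^\rho y/(1+\rho yI)$. Composing with the smooth transition map from $\Sigma'$ to $\Sigma_{e^s}$ gives \eqref{eq:G}. The case $x<0$ is the same. \qed

\subsection{Proof of Lemma~\ref{lem:off}}
Let $A_t=\int_0^t\lambda(1+x_uy_ug_1)\,du$, so that $\lambda/2\le\dot A_t\le2\lambda$. While the process is in the chart,
\begin{gather}
x_t=e^{A_t}(x+\e U_t),\qquad U_t=\int_0^te^{-A_u}(\sigma^1\cdot dB_u+\e\beta^1du),\notag\\
y_t=e^{-\rho\lambda t}y+\int_0^te^{-\rho\lambda(t-u)}\,O\big(|x_u|\sup|g_2|+\e^2\big)\,du+\e N_t,\label{eq:y}
\end{gather}
where $N_t=\int_0^te^{-\rho\lambda(t-u)}\sigma^2\cdot dB_u$. By the exponential martingale inequality, $\sup_t|U_t|$ has Gaussian tails. So does the supremum of $|N_t|$ over any unit time interval.

Call the step localized if the following three conditions hold.
\begin{enumerate}
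\item Until $\Sigma'$ is reached, $\e|U_t|\le|x|/2$ and $|y_t|<2$.
\item From then until the arrival, $X$ stays within a small fixed distance of the deterministic trajectory.
\item Throughout the step, $|G(X_t)|\le2|h|+|x|$.
\end{enumerate}
Stop the process at the first violation. A violation of (1) or (2) has probability at most $Ce^{-cx^2/\e^2}$.

Under (1), $|x_t|\ge\frac13|x_u|e^{\lambda(t-u)/2}$ for $u\le t$. So for each $p>0$, integrating up to the time $\Sigma'$ is reached,
\begin{equation}\label{eq:int}
\int|x_t|^p\,dt\le C_p,\qquad\int|x_t|^{-p}\,dt\le C_p|x|^{-p} .
\end{equation}
In particular $A_t=\lambda t+O(1)$. Together with (2) and (3), this gives the statements about time.

Since $b\cdot\nabla G=0$, It\^o's formula reads
\[
dG(X_t)=\e\,\sigma^*\nabla G\cdot dB_t+\e^2\Lc G\,dt .
\]
By \eqref{eq:G}, in the chart we have $|\nabla G|\le C(|G|/|x_t|+|x_t|^\rho)$ and $|\Lc G|\le C(|G|/x_t^2+1/|x_t|)$. In the tube both quantities are bounded. By (3) and \eqref{eq:int}, the martingale part has quadratic variation at most $C\Delta^2$, and the drift is at most $C\Delta\e/|x|$. The exponential martingale inequality gives the bound $Ce^{-cn^2}$ for a deviation $n\Delta$. A violation of (3) requires a deviation $|h|+|x|=(|x|/\e)\Delta$, so it has probability at most $Ce^{-cx^2/\e^2}$.

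Now let $x$, $\e/x$ and $h/x$ tend to $0$. The drift is $o(\e)$, and $\sup|G|/|x|\to0$ in probability. So the term $|G|/|x_t|$ contributes $o(\e^2)$ to the quadratic variation. The part of the path with $|x_t|\le d$ contributes $O(d^{2\rho}\e^2)+o(\e^2)$, and the rest of the path converges to a piece of $e^s$. Thus the quadratic variation divided by $\e^2$ converges in probability to the integral of $|\sigma^*\nabla G|^2$ along $e^s$ up to $\Sigma_{e^s}$. This integral is positive and finite. The martingale central limit theorem completes the proof. \qed

\subsection{Proof of Corollary~\ref{cor:step}}
For $K$ large, the generator applied to $\log(x^2+K\e^2)$ is at least $c>0$ in the chart. To check this, consider $x^2\ge K\e^2/2$ and $x^2\le K\e^2/2$ separately. So the mean exit time is at most $Cl$, and w.h.p.\ the exit time is at most $l^3$. By \eqref{eq:y}, w.h.p.\ $|y_t|\le3/2$ as long as $|x_t|\le d_1$, and $y_t\ge-C\e L$ as long as $|x_t|\le\e L$.

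(a) For the first claim, apply Lemma~\ref{lem:off} at the first time $|x_t|\ge\e L$. For the second, apply it at the first time $|x_t|\ge|x|+n\e$. At that time $|h|\le C(|x|+n\e)^\rho$ and $n\Delta\le n\e+|h|$. If $|x|+n\e>d_1$, the bound is trivial.

(b) We have $\kappa|\varphi(x)|/\Delta\ge cm$, which gives the first claim. The second is trivial if $m=|\xi|$ or $|\xi|\le K$. Otherwise $\Delta\le2\e$, so $|\xi'|\le m+C$ with probability at least $1/2$.

(c) Apply Lemma~\ref{lem:off} at the first time $|x_t|\ge\e L$. Only the case where $x_t$ then has the sign $s$ matters. At that time $sh\ge-\e$ w.h.p., and $\Delta\le\e+|h|/L$. So the conditional probability of $s\xi'\le-n$ is at most $C\exp(-c(n+|h|/\e)^2)+\neglig$. The conditional expectation of $e^{-|\xi'|}$ on $\{e'=e^s\}$ is at least $ce^{-2|h|/\e}$.

(d) Take $n=L^{2/3}$ in Lemma~\ref{lem:off}. \qed

\subsection{Proof of Lemma~\ref{lem:loop}}
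By \eqref{eq:tight}, the deterministic levels along the loop are all at least $c\hat h$. So the bound on $\Pp(\Rc^c)$ follows from Corollary~\ref{cor:step}(b).

During each step, let $H(z)$ be the level at which the deterministic orbit of $z$ completes the loop. Then $H(X_t)$ is continuous, starts at $\hat h$, and ends at $h'$. It stays in $[\hat h/2,2\hat h]$ as long as the steps are regular.

Maps of the form $ch^r(1+q(h))$, with $(h\partial_h)^iq=O(h^\delta)$ for some $\delta>0$, are closed under composition. So by \eqref{eq:G}, near the end of $e_i$,
\[
H=c\,|x|^{a_1}y^{a_2}(1+q),\qquad a_1=r_N/r_i\ge1,\qquad a_2=r_N/r_{i+1}\ge1 .
\]
Here $q$ and its derivatives with respect to $x\partial_x$ and $y\partial_y$ are $O(H^\delta)$. We have $|x|\ge cH^{1/a_1}$ and $H\le C|x|y$. Therefore
\[
|\partial_x^2H|\le C\big((a_1-1)+H^\delta\big)H/x^2\le CH^{\delta'-1}
\]
for some $\delta'>0$, both when $a_1=1$ and when $a_1>1$. The same bound holds for $\partial_y^2H$, while $\partial_x\partial_yH$ and $\nabla H$ are bounded. In the tubes $H=c|G|^{a_2}(1+q)$ with $G$ smooth, and the same bounds hold. The loop lasts at most $C\log(1/\hat h)$.

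Stop the process at the first violation of regularity. It\^o's formula gives
\[
H(X)-\hat h=\e M+O(\e^2\hat h^{\delta-1}),\qquad M=\int\sigma^*\nabla H\cdot dB .
\]
Near the end of $e_i$, we have $|\nabla H|\le C(H/|x_t|+H/y_t)$. Also $H/y_t\le C(H/|G|)|x_t|^\rho\le C|x_t|^\rho$. So \eqref{eq:int} gives $\langle M\rangle\le C$. The last tube, where $a_2=1$, gives $\langle M\rangle\ge c$ on $\Rc$. Since $\E[M;\Rc]=-\E[M;\Rc^c]$, the three moment bounds follow for $K$ large.

Finally, let $r_N=1$, $h\to0$ and $\e/h\to0$. By the same estimates, the $d$-neighborhoods of the saddles contribute $O(d^c)$ to $\langle M\rangle$. Outside them the path converges to the edges of $F$, and $\nabla H$ converges uniformly. The limit of $\nabla H$ is nonzero on the edges $e_i$ with $r_i=1$, and zero on the others. So $\langle M\rangle$ converges in probability to a constant $v_F>0$. \qed

\section{The local limit theorem}\label{sec:llt}

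A statement of the following kind is obtained in \cite{BCP} by Malliavin calculus. The version that we need follows from It\^o's formula applied to a Gaussian density. We write $\mathsf g_v$ for the centered Gaussian density with variance $v$.

Start at $(\e\xi,y_0)$, with $|\xi|\le L$ and $y_0\in\{1,1/2\}$. Let $\theta\ge0$, and assume that $\theta=0$ or $\rho(1+\theta)\le1$. Fix a small $\eta>0$, and define $t_*$ by $e^{\lambda t_*}=\e^{-\theta-\eta}$. Let $\zeta$ be the smallest of $t_*$, the first time $|x_t|\ge\e^{1-2\eta}$, and the first time $|y_t-y_0e^{-\rho\lambda t}|\ge\e^{1-3\eta}$. By \eqref{eq:y}, w.h.p.\ the last alternative does not occur.

For small $\eta$ we have $e^{-\rho\lambda t_*}\gg\e^{1-3\eta}$. Therefore w.h.p.\ $y_\zeta=y_0e^{-\rho\lambda\zeta}(1+o(1))$. Put
\begin{gather*}
Z_t=e^{-\lambda t}x_t/\e,\qquad \mathsf z=\e^{-\theta}Z_\zeta,\\
a(t)=|\sigma^1(0,y_0e^{-\rho\lambda t})|^2,\qquad v(t)=\int_t^\infty e^{-2\lambda u}a(u)\,du .
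\end{gather*}

\begin{lemma}\label{lem:llt}
Uniformly over $\xi$ and over intervals $I\subset[-\e^{-\eta/4},\e^{-\eta/4}]$,
\[
\Pp(\mathsf z\in I)=\e^\theta\Big(\int_I\mathsf g_{v(0)}(\xi-\e^\theta z)\,dz+O(\e^{\eta/2})\Big).
\]
\end{lemma}

\begin{proof}
Before $\zeta$, we have
\[
dZ_t=e^{-\lambda t}\big(\sigma^1\cdot dB_t+O(\e^{1-4\eta})\,dt\big),\qquad|\sigma^1(X_t)|^2=a(t)+O(\e^{1-3\eta}).
\]
Fix $|z|\le\e^{-\eta/2}$, and let $p_t=\mathsf g_{v(t)}(Z_t-\e^\theta z)$. Since $v'(t)=-e^{-2\lambda t}a(t)$, the main terms in It\^o's formula for $p_t$ cancel. The remaining drift is at most
\[
C\e^{1/2}\big(e^{-\lambda t}|\mathsf g'_{v(t)}|+e^{-2\lambda t}|\mathsf g''_{v(t)}|\big).
\]
The function $v(t)$ is comparable to $e^{-2\lambda t}\ge\e^C$. Distinguish whether the argument of $\mathsf g$ is smaller or larger than $L\sqrt{v(t)}$. This bounds the drift by $C\e^{1/2}L^2p_t+\neglig$. Since $t_*\le Cl$, Gronwall's inequality gives
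\[
\E p_\zeta=p_0\big(1+O(\e^{1/3})\big)+\neglig .
\]
If $\zeta<t_*$ because $|x_\zeta|=\e^{1-2\eta}$, then $|\mathsf z|\ge\e^{-\eta}$ and $|Z_\zeta|\ge c\e^{-2\eta}\sqrt{v(\zeta)}$. In that case $p_\zeta=\neglig$. So we may restrict the expectation to $\{\zeta=t_*\}$.

Now $\e^\theta\E[p_\zeta;\zeta=t_*]$ is the density at $z$, on this event, of $\mathsf z$ plus an independent Gaussian variable. That variable has standard deviation $\e^{-\theta}\sqrt{v(t_*)}=O(\e^\eta)$, so w.h.p.\ it is at most $\e^{\eta/2}$ in absolute value. Integrating over $I$, enlarged or shrunk by $\e^{\eta/2}$, proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exc}]
Apply Lemma~\ref{lem:llt} with $\theta$ equal to the cost of the arrow. This is allowed because $r_1\le r_j$. The event $|\mathsf z|<\e^{\eta/2}$ has probability $O(\e^{\theta+\eta/2})$ and can be discarded.

On its complement, $|x_\zeta|\ge\e^{1-\eta/2}$. So Lemma~\ref{lem:off} applies at the time $\zeta$, and w.h.p.\ the process takes the side $\sgn\mathsf z$. Suppose this side is $s$. By \eqref{eq:G},
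\[
G(X_\zeta)=s\,c\,(\e^{1+\theta}|\mathsf z|)^{\rho}(1+o(1)).
\]
By Corollary~\ref{cor:step}(d), w.h.p.\ the following arrivals are at
\begin{equation}\label{eq:levels}
x_i=s\,c_i\,(\e^{1+\theta}|\mathsf z|)^{r_i}(1+o(1)),
\end{equation}
as long as the right side is much larger than $\e L^{2/3}$.

If $r_j<1$, then $(1+\theta)r_i\le1$ for $1\le i\le j$. By \eqref{eq:levels}, the $j$-th arrival can then be in $\Lambda$ only if $|\mathsf z|\le L^C$, up to probability $\neglig$. This gives the bound $\e^\theta L^C$ on the mass of $T^a$. In case (i), $\mathsf z$ is tight. So in both cases we may assume that $\e^{\eta/2}\le|\mathsf z|\le L^C$.

Let the arrow be basic. Then $(1+\theta)r_i<1$ for $1\le i<j$. For $\eta$ small, these arrivals are at distances at least $\e^{1-\delta}$, so they are outside $\Lambda$. Lemma~\ref{lem:off}, applied to the last step, gives
\[
\xi'=s\,c\,|\mathsf z|^{r_j}\mathbf 1_{\{r_j\le1\}}(1+o(1))+\mathcal N_\e+o(1).
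\]
Conditionally on the past, $\mathcal N_\e$ has Gaussian tails up to $\neglig$, and it converges in law to a nondegenerate Gaussian variable $\mathcal N$.

In case (i), $\mathsf z$ converges in law to the Gaussian variable with mean $\lim\xi$ and variance $v(0)$. This gives the statements about $T^a$. The statement about time follows from \eqref{eq:levels} and Lemma~\ref{lem:off}.

In case (ii), the conditional expectation of $e^{-c(s\xi')_+}$ given $\mathsf z$ is at most $C\exp(-c'|\mathsf z|^{r_j})+\neglig$. Summing Lemma~\ref{lem:llt} over unit intervals gives the mass bound $Ce^{-|\xi|}+\e^\delta$. It also gives weak convergence to the measure
\[
e^{-c(s\xi')_+}\ \mathsf g_{v(0)}(\xi)\int_0^\infty\Pp\big(s\,c_j z^{r_j}+\mathcal N\in d\xi'\big)\,dz ,
\]
which has a positive density.

Finally, let $r_j<1$ and $r_i=r_j$ for some $1\le i<j$. On the event defining $T^a$, the $i$-th arrival is outside $\Lambda$. By Corollary~\ref{cor:step}(c) and (d), this forces $s\xi'\ge cL$ w.h.p. So the weighted measure in (ii) has mass $\neglig$.
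\end{proof}

\end{document}
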